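# Resonant heteroclinic tangencies and universal dynamics in the conservative Hénon map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that renormalized iterations of the quadratic maps $\bar x=y,\ \bar y=y^2-a-x$ approximate, in the $C^\infty$ topology, every area- and orientation-preserving embedding of the disc. It follows that every one-parameter area-preserving family which unfolds a quadratic homoclinic tangency with nonzero speed contains universal maps. This applies to the Hénon family, the standard family and the restricted three-body problem. The proof rescales first return maps repeatedly, and resonances between saddle multipliers add a free parameter at each step.

## 1. Introduction

The conservative Hénon map
$$H_a:\quad \bar x=y,\qquad \bar y=y^2-a-x \tag{1.1}$$
is the limit form of first return maps near a quadratic homoclinic tangency of an area-preserving diffeomorphism [MR]. Whatever occurs robustly in (1.1) therefore occurs near every such tangency. For example, Duarte [D08] found persistent tangencies in (1.1) and deduced that they appear in all generic conservative unfoldings.

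In this paper we determine how much dynamics the family (1.1) contains. Following Turaev [T03], an area-preserving map is called *universal* if its iterations, restricted to small discs and rescaled, approximate every area- and orientation-preserving embedding of the disc. Universality is known to be generic in the following cases:

1) [GTS07], in the Newhouse domain of the space of smooth or analytic area-preserving maps;

2) [GT], among area-preserving maps with an elliptic periodic point;

3) [T15], for the non-conservative version of the notion, in the absolute Newhouse domain.

Recently Mints and Turaev [MT] obtained restricted forms of universality for generic multidimensional maps and generic families. Garrido and Martín [GM] showed that every symplectic map of the disc is approximated by a renormalized Poincaré map of some model of celestial mechanics, where the model depends on the target and on the accuracy.

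The proofs in cases 1)–3) use tangencies of unbounded order, and hence an unbounded number of parameters. They leave open whether a *given* finite-parameter family, such as (1.1) or the standard family, contains a universal map. As far as we know, no polynomial universal map was known. We show that one parameter and one quadratic tangency are enough.

**Remark.** We do not claim that tangencies of high order occur in (1.1). The renormalized iterations of a one-parameter family form curves in the space of maps, and we prove that the union of these curves is dense. We obtain no estimate on the measure of the set of universal parameter values.

The starting point is an idea of Gonchenko and Ovsyannikov [GO]. Near a tangency to a resonant saddle, they tune the ratio of two multipliers so that two exponentially small terms of the first return map balance. The limit Hénon map then acquires an additional free coefficient. We use such a balance in two ways.

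* An exact cancellation of two exponentials creates a new tangency and keeps the old ones. This uses up one parameter. The mechanism goes back to the theory of moduli [P, GTS93].
* In a cycle of $m$ tangencies, the ratios of $m$ exponentials survive as coefficients of the limit map. They can be adjusted through the integer passage times, which uses up no parameter.

Thus $m$ independent tangencies give a limit family with $2m-1$ parameters. For $m\ge2$ we find $m+1$ independent tangencies in this limit family and repeat the construction. The step from one parameter to two uses the reversibility of (1.1). The limit map of that step was found in [DGGLS], and rescalings with many rounds were used in [T15, BT].

Section 2 contains the definitions and the statements. Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5.

## 2. Statement of the problem and main results

All maps and families are $C^\infty$. *Symplectic* means area- and orientation-preserving. A *renormalized iteration* of a symplectic map $f$ is a map $\psi^{-1}\circ f^n\circ\psi$, where $n\ge1$ and $\psi$ is an embedding of an open disc with constant Jacobian. The map $f$ is *universal* if its renormalized iterations are $C^\infty$-dense among symplectic embeddings of the closed unit disc into $\mathbb R^2$.

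For a set $\mathcal F$ of symplectic maps, let $\mathcal R(\mathcal F)$ be the set of symplectic diffeomorphisms of $\mathbb R^2$ which are limits, in $C^\infty$ on compact sets, of renormalized iterations of maps from $\mathcal F$. This set is closed and invariant under affine conjugacy. Moreover,
$$\mathcal G\subset\mathcal R(\mathcal F)\quad\Longrightarrow\quad \mathcal R(\mathcal G)\subset\mathcal R(\mathcal F). \tag{2.1}$$
Indeed, if $F_i=\psi_i^{-1}f_i^{n_i}\psi_i\to F$, then $\psi^{-1}F_i^n\psi\to\psi^{-1}F^n\psi$, and these maps are renormalized iterations of $f_i$ with charts $\psi_i\circ\psi$. A diagonal argument gives (2.1).

Our limit maps are defined by the recurrences
$$\beta_{j-1}x_{j-1}+\beta_jx_{j+1}=x_j^2-M_j, \tag{2.2}$$
where $\beta_j\neq0$ and $M_j$ are $m$-periodic real sequences. We call the symplectic map $(x_0,x_1)\mapsto(x_m,x_{m+1})$ an *$m$-chain*. Let $\mathcal C_m$ be the set of all $m$-chains, let $\mathcal C_2^{\rm sym}$ be the set of 2-chains with $M_1=M_2$, and let $\mathcal H=\{H_a:a\in\mathbb R\}$. The map $H_a$ is the 1-chain with $\beta=1$, $M=a$.

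Let $f_t$ be a family of symplectic maps. For a saddle $O$ we denote by $\lambda_O(t)$ its unstable multiplier and put $\ell_O=\log|\lambda_O|$. Suppose that arcs of $W^u(O)$ and $W^s(O')$ are graphs $y=g^u(x,t)$ and $y=g^s(x,t)$ in a symplectic chart, and that $\Delta=g^u-g^s$ has a nondegenerate critical point in $x$. The critical value $\mu(t)$ is the *splitting function*. When $\mu(t)=0$ we have a *tangency from $O$ to $O'$*. After a shift of $x$ and a scaling $(x,y)\mapsto(cx,y/c)$, both depending on $t$, we may assume that
$$\Delta=\mu(t)-x^2+O(x^3). \tag{2.3}$$
Several tangencies at the same value of $t$ are *independent* if the differentials of their splitting functions are linearly independent there.

We consider real-analytic families $f_t$ of symplectic diffeomorphisms of the plane, with $t$ in an open ball $T\subset\mathbb R^d$, which satisfy the following conditions for some $m\ge 2$.

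**A)** There is a finite set $\mathcal O$ of saddle fixed points depending analytically on $t$. For all $t$ and all $O,O'\in\mathcal O$, possibly equal, $W^u(O)\setminus\{O\}$ has a transverse intersection with $W^s(O')$.

**B)** For some $t$ there is a tangency between saddles of $\mathcal O$ with $d\mu\ne0$.

**C)** There are $O_1,\dots,O_m\in\mathcal O$ with negative multipliers such that the functions $1/\ell_{O_1},\dots,1/\ell_{O_m}$ are linearly independent over $\mathbb Q$.

**D)** The map $t\mapsto(\theta_O(t))_{O\in\mathcal O}$, where $\theta_O=\ell_O/\ell_{O_1}$, has rank at least $m$ at some point.

Passages near a saddle are described by the next lemma, which holds for any smooth symplectic family. Let $z\in W^s(O)\setminus\{O\}$ and $\bar z\in W^u(O)\setminus\{O\}$ at $t=t_0$. Take symplectic charts $(x,y)$ and $(\bar x,\bar y)$, smooth in $t$ and centred at these points for $t=t_0$, in which the corresponding arcs of $W^s(O)$ and $W^u(O)$ are the graphs of functions $g^s$ and $g^u$.

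**Lemma 1.** *There is $n_0$ with the following property. For large $k$ and small $x,\bar x,t-t_0$, exactly one orbit segment of length $k+n_0$ starts at abscissa $x$, follows the forward orbit of $z$ and then the backward orbit of $\bar z$, and ends at abscissa $\bar x$. Its ends satisfy*
$$y=g^s(x)-\lambda_O^{-k}\varphi_k(x,\bar x),\qquad \bar y=g^u(\bar x)+\lambda_O^{-k}\chi_k(x,\bar x). \tag{2.4}$$
*As $k\to\infty$, we have $\varphi_k\to\varphi$ and $\chi_k\to\chi$ with all derivatives in $(x,\bar x,t)$. The functions $\varphi$, $\chi$ and $\partial_{\bar x}\varphi=\partial_x\chi$ do not vanish.*

*Proof.* We use the standard cross-form of the local map [GST08]. For every $r$ there are $C^r$ coordinates $(\xi,\eta)$ near $O$, with $W^s_{loc}=\{\xi=0\}$ and $W^u_{loc}=\{\eta=0\}$, in which a segment of length $k$ is uniquely determined by $(\eta_0,\xi_k)$, and
$$\xi_0=\lambda_O^{-k}(\xi_k+o(1)),\qquad \eta_k=\lambda_O^{-k}(\eta_0+o(1)).$$
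The terms $o(1)$ are small in $C^r$ with respect to $(\eta_0,\xi_k,t)$.

Put $w=y-g^s(x)$ and $\bar w=\bar y-g^u(\bar x)$. Fixed iterates of $f_t$ connect the two charts with this neighbourhood. They have the form
$$\xi_0=w\,p(x,w),\quad \eta_0=\eta(x)+O(w),\qquad \eta_k=\bar w\,q(\bar x,\bar w),\quad \xi_k=\xi(\bar x)+O(\bar w),$$
where $p,q,\xi,\eta,\xi',\eta'$ do not vanish. Substituting (2.4) gives
$$-\varphi_k\,p(x,0)=\xi(\bar x)+o(1),\qquad \chi_k\,q(\bar x,0)=\eta(x)+o(1),$$
and the implicit function theorem applies. Finally, $dx\wedge dy=d\bar x\wedge d\bar y$ gives $\partial_{\bar x}\varphi_k=\partial_x\chi_k$. $\square$

The same holds for a saddle periodic orbit, with $k$ counting the turns around it.

Our results are the following.

**Theorem 1.** *If a family $f_t$ satisfies **A**–**D**, then $\mathcal C_m\subset\mathcal R(\{f_t\})$.*

**Theorem 2.** *The set $\mathcal R(\mathcal H)$ contains every symplectic diffeomorphism of $\mathbb R^2$.*

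**Theorem 3.** *Let $f_t$, $t\in\mathbb R$, be a $C^\infty$ family of symplectic surface diffeomorphisms. Suppose that a saddle periodic orbit of $f_0$ has a quadratic homoclinic tangency with $\mu'(0)\neq0$. Then there are open intervals accumulating at $t=0$ in which $f_t$ is universal for a residual set of $t$.*

**Corollary.** *Universality holds for:*

*(i) the Hénon map $H_a$, for a residual set of $a$ in some open subintervals of $(5,7)$;*

*(ii) the standard map $(x,y)\mapsto(2x-y+k\sin2\pi x,\ x)$ of the torus, for a residual set of $k$ in a half-line $[k_0,\infty)$;*

*(iii) a Poincaré map of the planar circular restricted three-body problem, for every sufficiently small positive mass ratio and a residual set of energies in some open intervals.*

## 3. Proof of Theorem 1

Let $\mathcal T_n\subset T$ be the set of parameters at which there are $n$ independent tangencies between saddles of $\mathcal O$. Lemmas 2 and 3 use only condition **A**.

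**Lemma 2.** *Let $\mu$ be the splitting function of a tangency from $O$ to $O'$ at $t_0$, and let $P,P'\in\mathcal O$. For large $p,q$ there are arcs of $W^u(P)$ and $W^s(P')$ whose splitting function, on a fixed neighbourhood of $t_0$, is*
$$\mu_{pq}=\mu+\lambda_O^{-p}\,b_{pq}+\lambda_{O'}^{-q}\,b'_{pq}. \tag{3.1}$$
*As $p,q\to\infty$, the functions $b_{pq}$ and $b'_{pq}$ converge in $C^1$ to nonvanishing functions of $t$. In particular, $\mu_{pq}\to\mu$ in $C^1$.*

*Proof.* At a transverse intersection of $W^u(P)$ with $W^s(O)$, choose a chart in which the arc of $W^u(P)$ is $\{x=0\}$. By Lemma 1, $W^u(P)$ contains the graph of $g^u+\lambda_O^{-p}\chi_p(0,\cdot)$ near the tangency. In the same way, $W^s(P')$ contains the graph of $g^s-\lambda_{O'}^{-q}\varphi_q(\cdot,0)$.

For $0\le s\le1$, let $x_s$ be the critical point of
$$\Delta+s\big(\lambda_O^{-p}\chi_p(0,\cdot)+\lambda_{O'}^{-q}\varphi_q(\cdot,0)\big).$$
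Differentiating the critical value in $s$ gives (3.1), with $b_{pq}=\int_0^1\chi_p(0,x_s)\,ds$ and $b'_{pq}=\int_0^1\varphi_q(x_s,0)\,ds$. These converge to $\chi(0,0)$ and $\varphi(0,0)$. $\square$

**Lemma 3.** *Let $t_0\in\mathcal T_n$, let $\Phi\not\equiv0$ be analytic on $T$, and let $P_i,P_i'\in\mathcal O$ for $1\le i\le n$. Arbitrarily close to $t_0$ there is a parameter at which $\Phi\ne0$ and there are $n$ independent tangencies, the $i$-th going from $P_i$ to $P_i'$.*

*Proof.* Suppose that $\Phi$ vanishes on $\mathcal T_n\cap U$ for an open neighbourhood $U$ of $t_0$. Take $t\in\mathcal T_n\cap U$ and complete its splitting functions $\mu_1,\dots,\mu_n$ to local coordinates centred at $t$.

Every coordinate axis contains points of $\mathcal T_n\setminus\{t\}$ converging to $t$. This is clear for the added coordinates. On the $\mu_i$-axis, take the zeros of the functions (3.1) built from $\mu_i$, with $q\gg p\to\infty$; these functions do not vanish at $t$. Hence $d\Phi(t)=0$.

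Thus the first partial derivatives of $\Phi$ also vanish on $\mathcal T_n\cap U$. By induction all derivatives do, so $\Phi\equiv0$, a contradiction.

We may therefore assume that $\Phi(t_0)\neq0$. Replace each $\mu_i$ by a function (3.1) for the pair $P_i,P'_i$. By the implicit function theorem, the new functions have a common zero close to $t_0$ at which their differentials are independent. $\square$

The next lemma is the first use of resonance.

**Lemma 4.** *Under conditions **A**–**D**, the set $\mathcal T_m$ is nonempty.*

*Proof.* By **B**, $\mathcal T_1\ne\emptyset$. Suppose that $\mathcal T_n\neq\emptyset$ with $1\le n<m$. Apply Lemma 3 with $\Phi$ a nontrivial $m\times m$ minor given by **D**. We obtain $t_0\in\mathcal T_n$ and $O\in\mathcal O$ such that $d\mu_1,\dots,d\mu_n,d\theta_O$ are independent at $t_0$. By Lemma 2, after a small change of $t_0$ we may also assume that the first tangency goes from $O$ to $O_1$.

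Take a curve through $t_0$ in $\{\mu_1=\dots=\mu_n=0\}$, parametrized by $s=\theta_O$, and put $s_0=\theta_O(t_0)>0$. On this curve the function (3.1) built from $\mu_1$ equals
$$\mu_{pq}=\lambda_O^{-p}b_{pq}+\lambda_{O_1}^{-q}b'_{pq}.$$
Take $p$ even. Since $\lambda_{O_1}<0$, we can choose the parity of $q$ so that the two terms have opposite signs. Then
$$\mu_{pq}=\lambda_O^{-p}b_{pq}\big(1-e^{\,p\,\ell_{O_1}\nu_{pq}}\big),\qquad 
\nu_{pq}=s-\frac qp+\frac{\log|b'_{pq}/b_{pq}|}{p\,\ell_{O_1}}.$$
Let $p,q\to\infty$ with $q/p\to s_0$. Then $\nu_{pq}\to s-s_0$ in $C^1$, so $\mu_{pq}$ has a simple zero on the curve near $t_0$. The differentials $d\mu_1,\dots,d\mu_n$ vanish on the tangent to the curve, and $d\mu_{pq}$ does not. This zero therefore belongs to $\mathcal T_{n+1}$. $\square$

We now rescale the first return map along a cycle. Consider a smooth symplectic family which has, at $t_0$, a tangency from $O_{j-1}$ to $O_j$ for each $j\in\mathbb Z/m$, where $m\geq1$. Write $\lambda_j=\lambda_{O_j}$ and $\ell_j=\ell_{O_j}$, and use charts (2.3). Let $\varphi^j_k,\chi^j_k$ describe the passage near $O_j$ from the $j$-th tangency to the next one. Put $c_j=\partial_{\bar x}\varphi^j(0,0)\ne0$, evaluated at $t_0$.

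**Lemma 5.** *Suppose that, along some sequence, $k_j\to\infty$, $h\to0$ and*
$$c_j\,\lambda_j(t_0)^{-k_j}/h\ \to\ \beta_j\neq0\qquad\text{for all } j. \tag{3.2}$$
*Then the chain (2.2) is a limit of renormalized iterations of maps $f_t$ with $t\to t_0$ in each of the following cases.*

*(a) The $m$ tangencies are independent, and $M_1,\dots,M_m$ are arbitrary.*

*(b) We have $m=2$, $d\mu_1\neq0$ and $M_1=M_2$. An area-preserving, orientation-reversing involution $R$ fixes $O_1$ and $O_2$, satisfies $Rf_tR=f_t^{-1}$ for all $t$, and takes the first tangency to the second.*

*Proof.* Let $x_j$ be the abscissa of an orbit in the $j$-th chart. By (2.4), the incoming and outgoing passages fit together exactly when
$$E_j(x_{j-1},x_j,x_{j+1}):=\Delta_j(x_j)+\lambda_{j-1}^{-k_{j-1}}\chi^{j-1}_{k_{j-1}}(x_{j-1},x_j)+\lambda_j^{-k_j}\varphi^j_{k_j}(x_j,x_{j+1})=0.$$
On a fixed neighbourhood, $E_j\to\Delta_j$ with all derivatives, including those in $t$. Hence there is a unique small $m$-periodic sequence $x^*_j(t)$ at which the derivative of each $E_j$ in its middle argument vanishes. Let $e_j(t)$ be the value of $E_j$ on this sequence. Then $e_j\to\mu_j$ in $C^1$, and $e_j(t_0)=O(h)$.

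In case (a) we can therefore solve
$$e_j(t)=h^2M_j,\qquad j=1,\dots,m, \tag{3.3}$$
with $t=t_0+O(h)$.

In case (b), take $(x,-y)\circ R$ as the second chart, where $(x,y)$ is the first one. Then $\Delta_2=\Delta_1$. The involution $R$ takes a passage near $O_j$ to a passage near $O_j$ of the same length, with its ends exchanged. Uniqueness in Lemma 1 gives $\varphi^j_k(x,\bar x)=\chi^j_k(\bar x,x)$, and so $E_2(x,x',x'')=E_1(x'',x',x)$. Uniqueness of $x^*$ now gives $x_1^*=x_2^*$ and $e_1\equiv e_2$. Thus (3.3) is a single equation, and it again has a solution $t=t_0+O(h)$.

Fix this $t$. Since $k_j=O(|\log|h||)$, relation (3.2) remains true with $t$ in place of $t_0$. Also $x_j^*=O(h)$. Put $x_j=x_j^*+hX_j$. Taylor's formula and the identity $\partial_{\bar x}\varphi^j=\partial_x\chi^j$ give
$$h^{-2}E_j=M_j-X_j^2+\beta_{j-1}X_{j-1}+\beta_jX_{j+1}+o(1)$$
in $C^\infty$ on compact sets. Solving successively for $X_{j+1}$, we find that the return map $(X_0,X_1)\mapsto(X_m,X_{m+1})$ converges to the chain.

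To obtain a chart with constant Jacobian, define $\psi(Y,X_1)=(x,y)$ near the first tangency by
$$x=x_1^*+hX_1,\qquad y=g_1^u(x)+\lambda_0^{-k_0}\chi^0_{k_0}(x_0^*,x)+h^2\beta_0Y.$$
By (2.4), $Y=X_0+o(1)$ in $C^\infty$ on compact sets. The limit in this chart is therefore the same. $\square$

The second use of resonance makes the limits (3.2) arbitrary.

**Lemma 6.** *Suppose that the analytic functions $1/\ell_1,\dots,1/\ell_m$ are linearly independent over $\mathbb Q$, and that at most one $\lambda_j$ is positive. For every $\delta>0$ there is an analytic function $\Phi\not\equiv0$ with the following property. If $\Phi(t_0)\neq0$, then for any nonzero numbers $c_j$ and $\beta_j^*$ there is a sequence satisfying (3.2) with*
$$\beta_j/\beta_j^*>0,\qquad |\log(\beta_j/\beta_j^*)|\le\delta\,\ell_j(t_0).$$

*Proof.* There is $K$ such that every orbit of a linear flow on $\mathbb R^m/\mathbb Z^m$ visits every cube of side $\delta$ at arbitrarily large times, provided that the frequencies satisfy no nontrivial integer relation with coefficients bounded by $K$. To see this, average along the orbit a trigonometric polynomial which has positive mean and is negative outside the cube. Its degree can be taken independent of the position of the cube. Put
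$$\Phi=\prod_{n\in\mathbb Z^m,\ 0<\|n\|_\infty\le K}\ \sum_j n_j/\ell_j .$$

Choose the sign of $h$ and the parities of the $k_j$ so that $c_j\lambda_j^{-k_j}/h$ has the sign of $\beta_j^*$. With $|h|=e^{-s}$ we have
$$\log\frac{c_j\lambda_j^{-k_j}}{h\beta_j^*}=2\ell_j\Big(\frac{s}{2\ell_j}-\Big\lfloor \frac{k_j}2\Big\rfloor-\gamma_j\Big)$$
for some constants $\gamma_j$. If $\Phi(t_0)\ne0$, all the brackets can be made at most $\delta/2$ in absolute value for arbitrarily large $s$. It remains to pass to a convergent subsequence. $\square$

To finish the proof of Theorem 1, fix a chain with coefficients $\beta_j^*,M_j$, and a point of $\mathcal T_m$ given by Lemma 4. For $\delta>0$, take $\Phi$ from Lemma 6. Lemma 3 provides a nearby parameter with $\Phi\neq0$ and with independent tangencies from $O_{j-1}$ to $O_j$, $j\in\mathbb Z/m$. By Lemmas 5(a) and 6, $\mathcal R(\{f_t\})$ contains a chain with the same $M_j$ and with $\beta_j=\beta^*_j(1+O(\delta))$. Let $\delta\to0$. $\square$

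## 4. Proof of Theorem 2

We first find a horseshoe and a tangency in (1.1). Orbits of $H_a$ are the solutions of
$$x_j^2=a+x_{j-1}+x_{j+1}.$$
We code them by signs, as in the anti-integrable approach of [AA, SM]. Call a sequence $s_j=\pm1$ *admissible* if there is no $j$ with $s_{j-1}=s_{j+1}=-1$.

**Lemma 7.** *For $a\geq5$, every admissible $N$-periodic sequence defines a saddle fixed point of $H_a^N$. It is analytic in $a$, and its multipliers have the sign of $s_1\cdots s_N$. These saddles satisfy **A**. For some $a_*\in(5,7)$, the saddle with all $s_j=1$ has a quadratic homoclinic tangency with $\mu'(a_*)\neq0$.*

*Proof.* Let $\rho=1+\sqrt{1+a}$. Then $\rho^2=a+2\rho$ and $a-\rho>3/2$. For an admissible sequence, consider the operator
$$(x_j)\mapsto\big(s_j\sqrt{a+x_{j-1}+x_{j+1}}\,\big)\qquad\text{on the set }\{3/2\le s_jx_j\le\rho\}. \tag{4.1}$$
The radicands lie in $[3,\rho^2]$. So the operator preserves this set and contracts the supremum norm by the factor $1/\sqrt3$. Its fixed points, for all admissible sequences, form a compact invariant set.

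The variational equation is $w_{j+1}=2x_jw_j-w_{j-1}$, with $|2x_j|\geq3$. Hence the set is uniformly hyperbolic, and on the unstable solution $w_{j+1}/w_j$ has the sign $s_j$.

Sequences that agree on a half-line give asymptotic orbits. Any two periodic admissible sequences can be joined through a long block of plus signs with one minus in its middle. The resulting orbit lies in the hyperbolic set, so it is a transverse intersection. This proves **A**.

Now fix $x_0=x\in[-1,1]$ and apply (4.1) for $j\geq1$, with $s_1=-1$ and $s_j=1$ for $j\ge2$. We obtain a solution, smooth in $(x,a)$, which tends to $\rho$. Write $x_1=\zeta(x,a)$. In the $(x_0,x_1)$-plane, the graph of $\zeta$ lies in the stable manifold of the fixed point $(\rho,\rho)$. By the symmetry $j\mapsto-j$, the graph of $x^2-a-\zeta$ lies in its unstable manifold. The difference of the two functions is
$$D(x,a)=a+2\zeta(x,a)-x^2 .$$

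The recurrence gives successively $x_j\geq\sqrt8$ for $j\geq3$, then $x_2^2>3/2+\sqrt8>4$, and then $x_1^2>a+x+2\geq 6$. So $|2x_j|\geq4$ for all $j\geq1$. Each derivative $w_j$ of $x_j$ is a bounded solution of an equation $2x_jw_j=w_{j-1}+w_{j+1}+r_j$, $j\geq1$. Taking suprema over $j\ge1$ gives the following bounds.

* For $\partial_x$ we have $w_0=1$ and $r_j=0$, so $|w_j|\le1/3$.
* For $\partial_x^2$ we have $w_0=0$ and $|r_j|\le2/9$, so $|w_j|\le1/9$.
* For $\partial_a$ we have $w_0=0$ and $r_j=1$, so $|w_j|\le1/2$, and then $|w_1|\le3/8$.

Consequently $D_{xx}<0$, $D_a\geq1/4$, and $D$ attains its maximum in $x$ at a point with $|x|\le1/3$. For $a=5$ we have $\zeta^2>20/3>25/4$ at this point, so the maximum is negative. For $a=7$ we have $D(0,7)>7-2\sqrt{11}>0$. The maximum therefore has a simple zero $a_*\in(5,7)$. $\square$

To verify **C** and **D**, we use the recurrences
$$y_j^2=1+u_jy_{j-1}+v_jy_{j+1}. \tag{4.2}$$
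If $u_j=v_j=\varepsilon=a^{-1/2}$, the substitution $x_j=y_j/\varepsilon$ gives the Hénon recurrence. We call this set of coefficients, with $a\geq5$, the *Hénon ray*.

For $m\geq2$ we take parameters $t=(\sigma_1,\dots,\sigma_m,\tau)$, with $\sigma_j>0$ and $0<\tau<1$, and define $m$-periodic coefficients by
$$u_{j+1}=\tau_j\sigma_j,\quad v_{j-1}=(1-\tau_j)\sigma_j,\qquad \tau_1=1-\tau,\quad\tau_2=\tau,\quad\tau_j=\tfrac12\ \ (3\le j\le m). \tag{4.3}$$
This family contains the Hénon ray. The products of the $u_j$ and of the $v_j$ over a period are equal, so there is a positive $m$-periodic sequence $r_j$ with $(r_j/r_{j+1})^3=u_{j+1}/v_j$. The substitution $x_j=r_jy_j$ turns (4.2) into (2.2), with $M_j=r_j^2$ and $\beta_j=v_jr_j^2/r_{j+1}$. If $m=2$ and $\sigma_1=\sigma_2$, then $r_1=r_2$, and the chain belongs to $\mathcal C_2^{\rm sym}$.

The saddles of Lemma 7 continue analytically to a neighbourhood of the ray. We label them by the set $I\subset\mathbb Z/N$ of their minus signs.

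**Lemma 8.** *(a) Fix $N$ and admissible sets $I$ of pairwise different cardinalities. The functions $1/\ell_I$ are linearly independent on every interval of the Hénon ray.*

*(b) Let $N\geq5$ be a multiple of $m$, and let $I_1$ be admissible. In the family (4.3), the map $t\mapsto(\ell_I/\ell_{I_1})_I$ has rank $m+1$ at all points of the ray outside a discrete set.*

*Proof.* Let $u_j,v_j=O(\varepsilon)$ be small. The periodic solution with signs $s_j$ is analytic in $(u,v)$ near zero, and
$$y_j=s_j+\tfrac12s_j(u_js_{j-1}+v_js_{j+1})+O(\varepsilon^2).$$
For the unstable solution of the variational equation put $\kappa_j=v_jw_{j+1}/w_j$. Then $\kappa_j=2y_j-u_jv_{j-1}/\kappa_{j-1}$. So $\kappa_j$ is also analytic near zero, and
$$\log|\kappa_j/2|=\tfrac12\log(1+u_jy_{j-1}+v_jy_{j+1})-\tfrac14u_jv_{j-1}s_{j-1}s_j+O(\varepsilon^3).$$
The multiplier is $\prod_{j=1}^N\kappa_j/v_j$. Expanding the logarithm and summing, we get
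$$\ell_I=\sum_{j=1}^N\Big[\log\frac2{v_j}+\frac{\sigma_j}2s_j+\frac{\omega_j}4s_js_{j+1}-\frac14(u_js_{j-1}+v_js_{j+1})^2\Big]+O(\varepsilon^3), \tag{4.4}$$
where
$$\sigma_j=u_{j+1}+v_{j-1},\qquad \omega_j=\sigma_jv_j+\sigma_{j+1}u_{j+1}-u_{j+1}v_j=\sigma_j\sigma_{j+1}-v_{j-1}u_{j+2}.$$
The remainder is analytic in $(u,v)$ near zero.

(a) On the ray, $\ell_I=N\log(2/\varepsilon)+g_I(\varepsilon)$, where $g_I$ is analytic at $0$ and $g_I'(0)=N-2|I|$. A relation $\sum n_I/\ell_I=0$ on an interval extends to the whole ray by analyticity. Continuing it around $\varepsilon=0$ adds arbitrary multiples of $2\pi i$ to the logarithm. Thus the rational function $z\mapsto\sum n_I/(z+g_I(\varepsilon))$ has infinitely many zeros. The numbers $g_I(\varepsilon)$ are distinct for small $\varepsilon>0$, so all $n_I$ vanish.

(b) By (4.3) and (4.4),
$$W_j:=\ell_\emptyset-\ell_{\{j\}}=\sigma_j+O(\varepsilon^2),\qquad 1\le j\le m,$$
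$$W_0:=\ell_\emptyset-\ell_{\{1\}}-\ell_{\{2\}}+\ell_{\{1,2\}}=\omega_1+O(\varepsilon^3)=(1-\tau^2)\sigma_1\sigma_2+O(\varepsilon^3).$$
Use the coordinates $(\log\sigma_1,\dots,\log\sigma_m,\tau)$, in which differentiation preserves the orders of the remainders. As $\varepsilon\to0$ along the ray,
$$d\log W_j\to d\log\sigma_j,\qquad d\log W_0\to d\log\sigma_1+d\log\sigma_2-\tfrac43\,d\tau,\qquad d\log\ell_{I_1}\to0 .$$
Hence the Jacobian determinant of $(W_0/\ell_{I_1},\dots,W_m/\ell_{I_1})$ is nonzero for large $a$. It is analytic along the ray, so its zeros are isolated. These $m+1$ functions are linear combinations of the ratios $\ell_I/\ell_{I_1}$, which proves (b). $\square$

**Step 1: $\mathcal C_2^{\rm sym}\subset\mathcal R(\mathcal H)$.** The maps $f_a=H_a^3$ are reversed by $R(x,y)=(y,x)$. Let $O_1$ and $O_2$ be the saddles with $I=\emptyset$ and $I=\{2\}\subset\mathbb Z/3$. Both sign sequences are invariant under $j\mapsto1-j$, so $R$ fixes both saddles. The multiplier of $O_2$ is negative, and $1/\ell_1,1/\ell_2$ are independent by Lemma 8(a).

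For $\delta>0$, take $\Phi$ from Lemma 6. By Lemma 7 and Lemma 3 with $n=1$, there is a parameter near $a_*$ at which $\Phi\ne0$ and there is a tangency from $O_2$ to $O_1$ with $d\mu\neq0$. Its image under $R$ closes the cycle. Apply Lemmas 5(b) and 6, and let $\delta\to0$.

**Step 2: $\mathcal C_2\subset\mathcal R(\mathcal C_2^{\rm sym})$, and $\mathcal C_{m+1}\subset\mathcal R(\mathcal C_m)$ for $m\geq2$.** Take a multiple $N$ of $m$ with $N\geq6(m+1)$. Let $f_t:(y_0,y_1)\mapsto(y_N,y_{N+1})$ be defined by (4.2) and (4.3), with $t$ in a small ball around the point $a_*$ of the ray. Each $f_t$ is linearly conjugate to an iterate of an $m$-chain.

Let $\mathcal O$ consist of all admissible $N$-periodic saddles, and let $O_i$ correspond to
$$I=\{3,6,\dots,3(2i-1)\},\qquad 1\le i\le m+1.$$
These sets have different odd cardinalities. Lemmas 7 and 8 give **A**–**D** with $m+1$ in place of $m$. Theorem 1 yields $\mathcal C_{m+1}\subset\mathcal R(\mathcal C_m)$.

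For the first inclusion, take $m=2$ and restrict the family to the plane $\sigma_1=\sigma_2$. This plane contains the ray, so **A**–**C** still hold. The map of Lemma 8(b) is an immersion at most points of the ray, so its restriction has rank 2 there. Theorem 1 applies with $m=2$.

Steps 1 and 2, together with (2.1), show that $\mathcal R(\mathcal H)$ contains all chains.

**Step 3: approximation by chains.** For a polynomial $P$, put $G_P(x,y)=(y,P(y)-x)$. Let $\Gamma$ be the set of finite compositions of such maps with $\deg P\le2$. A composition corresponds to a periodic recurrence $x_{j-1}+x_{j+1}=P_j(x_j)$.

Suppose that each $P_j$ has a nonzero quadratic coefficient $\alpha_j$, and let $z_j$ be its critical point. Substitute $x_j=z_j+\alpha_j^{-1/3}X_j$ and multiply the $j$-th equation by $\alpha_j^{-1/3}$. The result is (2.2) with $\beta_j=(\alpha_j\alpha_{j+1})^{-1/3}$. Since $\mathcal R(\mathcal H)$ is closed, it contains $\overline\Gamma$.

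The map $G_0$ has order four, and $G_PG_0^{-1}(x,y)=(x,y+P(x))$. Therefore $\Gamma$ is a group. It contains $SL(2,\mathbb R)$ and the Hamiltonian flows of $l,l^2,l^3$ for every linear form $l$.

We next use the usual commutator argument (compare [AL]). Let $\mathfrak g$ be the set of polynomials $K$ for which there are $k\geq1$ and a smooth family $g_s\in\Gamma$ with
$$g_s=\mathrm{id}+s^kV_K+O(s^{k+1}),$$
where $V_K$ is the Hamiltonian vector field of $K$. Reparametrizing $s$ and taking compositions and inverses shows that $\mathfrak g$ is a vector space. Taking commutators shows that it is closed under Poisson brackets. Cubes of linear forms span the cubic forms, so $x^2y\in\mathfrak g$. Since $\{x^d,x^2y\}=d\,x^{d+1}$, every polynomial $K(x)$ belongs to $\mathfrak g$.

For such $K$ and $s=n^{-1/k}$, the map $g_s$ differs from the time-$1/n$ map of $V_K$ by $o(1/n)$ in $C^\infty$ on compact sets. By convergence of Euler's method, applied also to the variational equations, $g_s^n$ tends to the time-one map. Hence $\overline\Gamma$ contains all polynomial shears $(x,y+P(x))$. It therefore contains all compositions of maps $G_P$ of arbitrary degrees.

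Turaev proved that every symplectic diffeomorphism of $\mathbb R^2$ is approximated by such compositions, in $C^r$ on any compact set and for any $r$ ([T03]; see also [T15, Lemma 2]). This proves Theorem 2. $\square$

## 5. Proof of Theorem 3 and the Corollary

Call $t_0$ a *tangency value* of a one-parameter family if some saddle periodic orbit has a quadratic homoclinic tangency at $t_0$ with $\mu'(t_0)\ne0$. We claim that universal maps are residual in every interval in which tangency values are dense.

At a tangency value, apply Lemma 5(a) with $m=1$ and $h=c_1\lambda_1(t_0)^{-k_1}$. It gives
$$\mathcal H\subset\mathcal R(\{f_t:|t-t_0|<\delta\})\qquad\text{for every }\delta>0.$$
By Theorem 2 and (2.1), the set on the right contains all symplectic diffeomorphisms of the plane. Every symplectic embedding of the closed disc extends to such a diffeomorphism: join it to the inclusion through symplectic embeddings and cut off the generating Hamiltonian.

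Let $\{\mathcal U_i\}$ be a countable base of nonempty open sets in the space of these embeddings. Let $J_i$ be the set of $t$ for which $f_t$ has a renormalized iteration in $\mathcal U_i$. This set is open, and we have just shown that its closure contains every tangency value. For $t\in\bigcap_iJ_i$ the map $f_t$ is universal. The claim follows.

Duarte [D08] proved that every tangency value of a smooth area-preserving family is accumulated by intervals in which tangency values are dense. The new tangencies lie in any prescribed neighbourhood of the original saddle and homoclinic orbit. Together with the claim, this proves Theorem 3. The argument involves only that neighbourhood, so it also applies to Poincaré maps. $\square$

Part (i) of the Corollary follows from Theorem 3 and Lemma 7. Part (ii) follows from the claim, because tangency values of the standard family are dense in a half-line [D94]. For (iii), Baldomá, Giralt and Guardia [BGG] proved that, for every sufficiently small positive mass ratio, the energy unfolds generically a quadratic homoclinic tangency to a Lyapunov periodic orbit near $L_3$. Theorem 3 applies to the corresponding Poincaré maps, written in Darboux coordinates. $\square$
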